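\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}

\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathcal{C}}
\newcommand\G{\mathcal{G}}
\newcommand\I{\mathcal{I}}
\newcommand\Mod{\operatorname{Mod}}
\newcommand\lk{\operatorname{lk}}
\newcommand\add{\mathsf{add}}
\newcommand\test{\mathsf{test}}
\newcommand\In{\mathsf{in}}
\newcommand\Out{\mathsf{out}}

\title[Right-angled Artin subgroups of mapping class groups]{The undecidability of right-angled Artin subgroups of mapping class groups and braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
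We consider the problem of deciding which right-angled Artin groups embed in the mapping class group of a fixed surface $\Sigma$. We prove that if $\Sigma$ has genus at least $16$ or at least $33$ punctures, then the set of defining graphs of these groups is not recursively enumerable. The problem is therefore unsolvable for all but finitely many orientable surfaces of finite type. It is also unsolvable for every braid group on at least $32$ strands.

Our main tool comes from the model theory of the curve graph, where Disarlo, Koberda and de la Nuez Gonz\'alez use rigid tuples of curves to define subsurface stabilizers. We show that such definitions can be imposed on an arbitrary embedding of a right-angled Artin group, using auxiliary curves that create no unwanted relations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we use definability in the curve graph to study the subgroups of mapping class groups. The work has two parts:
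\begin{enumerate}
\item \textbf{An interpretation theorem.} We translate questions about multitwists on prescribed multicurves, with unknown exponents, into questions about abstract embeddings of right-angled Artin groups.
\item \textbf{An application to a decision problem.} We show that multitwists on a fixed surface can simulate an arbitrary computation, in a way that no choice of exponents can disrupt.
\end{enumerate}

\subsection{Motivation: right-angled Artin groups and the curve graph}

Let $\Sigma$ be a connected orientable surface of genus $g$ with $b$ punctures, and let $\xi(\Sigma)=3g-3+b$. We write $\Mod(\Sigma)$ for its mapping class group and $\C(\Sigma)$ for its curve graph. The right-angled Artin group $A(\Lambda)$ on a finite graph $\Lambda$ is generated by the vertices of $\Lambda$, subject to the relations that adjacent vertices commute.

\begin{prob}\label{p:main}
Which right-angled Artin groups embed in $\Mod(\Sigma)$? Is there an algorithm which decides, given $\Lambda$, whether $A(\Lambda)$ embeds in $\Mod(\Sigma)$?
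\end{prob}

Koberda~\cite{Kob} proved that it is sufficient for $\Lambda$ to be an induced subgraph of $\C(\Sigma)$. Kim and Koberda proved that it is necessary for $\Lambda$ to be an induced subgraph of the clique graph of $\C(\Sigma)$~\cite{KK14}. They also showed that Koberda's condition is necessary when $\xi(\Sigma)<3$, and is not necessary when $\xi(\Sigma)>3$~\cite{KK16}. Aougab, Biringer and Gaster~\cite{ABG} gave an algorithm recognizing the finite induced subgraphs of $\C(\Sigma)$, so Problem~\ref{p:main} has a positive answer when $\xi(\Sigma)<3$. The lack of an algorithm in general is noted by Katayama and Kuno~\cite[Section 4]{KaKu}. Recent obstructions are due to Oh and Park~\cite{OP}. Parallel methods give algorithms for embeddings between right-angled Artin groups in the two-dimensional and square-free settings~\cite{KK13,CR,AGH}.

\subsection{The main results of the paper}

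We answer the algorithmic question in Problem~\ref{p:main} negatively, even when the surface is fixed.

\begin{theorem}\label{t:main}
Suppose that $g\geq 16$ or $b\geq 33$. Then the set of finite graphs $\Lambda$ for which $A(\Lambda)$ embeds in $\Mod(\Sigma)$ is not recursively enumerable. In particular, no algorithm decides whether $A(\Lambda)$ embeds in $\Mod(\Sigma)$.
\end{theorem}

\begin{corollary}\label{c:braid}
For each $n\geq 32$, the set of finite graphs $\Lambda$ for which $A(\Lambda)$ embeds in the braid group $B_n$ is not recursively enumerable.
\end{corollary}

Thus the gap between the sufficient and the necessary condition above cannot be closed by any criterion asserting the existence of a finite configuration of curves with effectively checkable properties. We have not tried to optimize the constants, and our argument leaves open the finitely many remaining surfaces with $\xi(\Sigma)\geq3$.

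Theorem~\ref{t:main} rests on the following result. The terms are defined in Section~\ref{s:framework}. Informally, a multitwist system prescribes the supports of some multitwists together with one further curve $z$. A faithful weight is a choice of exponents for which only the obvious words in the multitwists are supported away from $z$.

\begin{theorem}\label{t:interp}
Suppose that $g\geq16$ or $b\geq 33$. From a multitwist system on $\Sigma$ one can compute a finite graph $\Lambda$ such that $A(\Lambda)$ has trivial center, and such that $A(\Lambda)$ embeds in $\Mod(\Sigma)$ if and only if the system admits a faithful weight.
\end{theorem}

Several problems about \emph{given} subgroups of mapping class groups are known to be unsolvable. Bridson~\cite{Bri} treated finitely presented subgroups in large genus, and Kazachkov~\cite{Kaz} recently found free subgroups with unsolvable membership problem whenever $\xi(\Sigma)\geq2$. Yang and Zhang~\cite{YZ} used Kazachkov's construction to show that one cannot decide whether two given integral matrices are free generators. In Problem~\ref{p:main} no homomorphism is given, and one must control all homomorphisms at once. The closest earlier result of this kind that we know is Kunc's theorem~\cite{Kun} that the existence of an embedding between two trace monoids is not a recursively enumerable property. His weak morphisms, which send letters to products of commuting letters, are analogous to our multitwists.

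\subsection{Some ideas in the proofs}

Disarlo, Koberda and de la Nuez Gonz\'alez~\cite[Section 4]{DKN} interpret their augmented Cayley graph of the mapping class group in $\C(\Sigma)$ as follows. The disjointness pattern of a finite rigid tuple determines that tuple up to a mapping class. The group supported on a subsurface is the stabilizer of a finite tuple. Hence membership in that group is expressed by finitely many disjointness conditions on auxiliary curves. We use this idea with commutation in place of disjointness. The auxiliary curves become additional vertices of $\Lambda$, and they force every embedding of $A(\Lambda)$ to send designated generators to multitwists on designated multicurves, up to powers and conjugation.

There is a new difficulty. Additional variables in a formula are harmless, but additional generators of a group may satisfy additional relations. For instance, a rigid tuple might contain all the components of one of our multicurves. We therefore need auxiliary curves that cross every curve of the system. We find them by taking generic steps, detected by subsurface projections as in~\cite[Sections 6 and 7]{DKN}, until we are far away in $\C(\Sigma)$. There we link copies of one rigid set, using Wright's theorem that spheres in $\C(\Sigma)$ are connected~\cite{Wri}.

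To simulate a computation, we regard some curves as registers and each multitwist as an instruction. An instruction has a private curve, which obstructs cancellation unless certain registers are empty. The unknown exponents will only change the units in which the registers are measured.

\subsection{Guide to the paper}

Section~\ref{s:background} lists the results that we quote, and Section~\ref{s:framework} introduces multitwist systems. Section~\ref{s:pin} constructs the auxiliary curves, and Section~\ref{s:interp} proves Theorem~\ref{t:interp}. Section~\ref{s:counter} associates a multitwist system to a counter machine. Section~\ref{s:words} analyzes its weights and proves Theorem~\ref{t:main} and Corollary~\ref{c:braid}.

\section{Background}\label{s:background}

From now on, $\Sigma$ is a fixed surface with $g\geq16$ or $b\geq33$.

\subsection{Mapping class groups and curve graphs}

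We follow~\cite{FM}. A \emph{curve} is an isotopy class of essential nonperipheral simple closed curves. Two curves \emph{cross} if their intersection number is positive. Distinct curves that do not cross are \emph{disjoint}, and such pairs are the edges of $\C(\Sigma)$. We write $d$ for the distance in $\C(\Sigma)$, $\Mod^\pm(\Sigma)$ for the extended mapping class group, and $T_\alpha$ for the Dehn twist about $\alpha$.

A nontrivial power of $T_\alpha$ determines $\alpha$, and a mapping class commuting with it fixes $\alpha$. Nontrivial powers of $T_\alpha$ and $T_\beta$ commute if and only if $\alpha$ and $\beta$ do not cross. Stabilizers of curves are finitely generated, and $\C(\Sigma)$ has finitely many orbits of edges. We regard a set $X$ of curves as an induced subgraph of $\C(\Sigma)$, so that $A(X)$ is defined.

\begin{theorem}[Koberda~\cite{Kob}]\label{t:kob}
For a finite set $X$ of curves and all large $N$, the map $x\mapsto T_x^N$ embeds $A(X)$ in $\Mod(\Sigma)$.
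\end{theorem}

\begin{theorem}[See~\cite{BLM,Iva92}]\label{t:blm}
Abelian subgroups of $\Mod(\Sigma)$ have rank at most $\xi(\Sigma)$. A pseudo-Anosov mapping class has virtually cyclic centralizer. Every other mapping class of infinite order has a nonempty canonical reduction system, which is a multicurve preserved by its centralizer.
\end{theorem}

\begin{theorem}[Aramayona--Leininger~\cite{AL}]\label{t:al}
Every finite set of curves lies in a finite set $X$ with the following properties. The pointwise stabilizer of $X$ in $\Mod^\pm(\Sigma)$ is trivial, and every injective simplicial map $X\to\C(\Sigma)$ is induced by an element of $\Mod^\pm(\Sigma)$.
\end{theorem}

Let $W\subseteq\Sigma$ be a connected essential subsurface of complexity at least two. A curve \emph{cuts} $W$ if it cannot be isotoped off $W$. For two such curves, $d_W$ denotes the distance between their projections to $\C(W)$. Two curves at distance at least three in $\C(W)$ fill $W$.

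\begin{theorem}[Masur--Minsky~\cite{MM1,MM2}]\label{t:mm}
There is a constant $M$ such that the following hold.
\begin{enumerate}
\item If $\alpha,\beta$ cut $W$ and do not cross, then $d_W(\alpha,\beta)\leq M$.
\item If $\psi$ is pseudo-Anosov on $W$ and $\gamma\in\C(W)$, then $d_W(\gamma,\psi^N\gamma)\to\infty$.
\item If $W\neq\Sigma$ and every vertex of some geodesic from $\alpha$ to $\beta$ cuts $W$, then $d_W(\alpha,\beta)\leq M$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Wright~{\cite[Theorem 1.1]{Wri}}]\label{t:wright}
If $\xi(\Sigma)\geq4$, then for every curve $\omega$ and every $r$, the curves at distance exactly $r$ from $\omega$ span a connected subgraph.
\end{theorem}

By following geodesics toward $\omega$, one sees that the curves at distance at least $r$ from $\omega$ also span a connected subgraph.

Algorithms take curves as paths transverse to a fixed triangulation, and mapping classes as words in fixed generators. By removing bigons and inspecting complementary regions, one can decide whether curves are equal, whether they cross, and what subsurface they fill.

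\subsection{Right-angled Artin groups}\label{ss:raag}

For a set $U$ of vertices of $\Lambda$, the subgroup $A(U)$ is a retract of $A(\Lambda)$, and $A(U)\cap A(U')=A(U\cap U')$. The centralizer of a vertex $y$ is generated by $y$ and its link $\lk(y)$. The center is generated by the vertices adjacent to all others.

A \emph{power map} is an endomorphism of $A(\Lambda)$ raising each vertex to a nonzero power. By the normal form for graph products~\cite{Gre}, a power map is injective, and the preimage of $A(U)$ under it is $A(U)$.

If $T$ is a set of pairwise nonadjacent vertices, then $A(\Lambda)$ is a multiple HNN extension of $A(\Lambda\setminus T)$, in which the stable letter $y\in T$ centralizes $A(\lk y)$. We will apply Britton's lemma~\cite[Section IV.2]{LS} to such splittings.

\section{Framework}\label{s:framework}

\subsection{Basic multicurves and generic curves}

\begin{definition}[Basic curves]
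If $g\geq16$, a multicurve is \emph{basic} if it has at most four components and their union is nonseparating. If $g<16$, a multicurve is \emph{basic} if it has at most four components, each bounding a twice-punctured disk. We allow the empty multicurve. A curve $\gamma$ is basic if $\{\gamma\}$ is.
\end{definition}

For a basic multicurve $K$, let $W_K$ be the unique component of $\Sigma\setminus K$ that is not a twice-punctured disk. A curve cuts $W_K$ if and only if it does not belong to $K$. Moreover, $\C(W_K)$ contains basic curves of $\Sigma$.

\begin{lemma}\label{l:stab}
Let $K$ be basic, and let $\alpha,\beta\in\C(W_K)$ fill $W_K$. Then every mapping class fixing $\alpha$ and $\beta$ has a positive power in $\langle T_x\mid x\in K\rangle$.
\end{lemma}

\begin{proof}
The curves crossing neither $\alpha$ nor $\beta$ are those of $K$, so $K$ is preserved. By the Alexander method, some power is trivial on each component of $\Sigma\setminus K$. It is then a product of twists about $K$; see~\cite[Propositions 2.8 and 3.20]{FM}.
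\end{proof}

The last assertion below is the usual way of moving away from a point in $\C(\Sigma)$; compare~\cite{Wri}.

\begin{lemma}[Generic curves]\label{l:generic}
Let $K$ be basic, and let $Y$ be a finite set of curves. There are basic curves $\alpha,\beta\in\C(W_K)$ which fill $W_K$ and which both cross every curve of $Y\setminus K$. If $K=\{\gamma\}$, we may also arrange that
\[d(y,\alpha)=d(y,\beta)=d(y,\gamma)+1\qquad\text{for all }y\in Y.\]
\end{lemma}

\begin{proof}
Choose a basic curve $\delta\in\C(W_K)$ and a mapping class $\psi$ that is supported and pseudo-Anosov on $W_K$. Put $\alpha=\psi^N\delta$ and $\beta=\psi^{2N}\delta$. For large $N$ these curves fill $W_K$, and their $d_{W_K}$--distance from each $y\in Y\setminus K$ exceeds $M$. Hence they cross $y$. If $K=\{\gamma\}$, then by Theorem~\ref{t:mm}(3) every geodesic from $y$ to $\alpha$ or to $\beta$ passes through $\gamma$.
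\end{proof}

\subsection{Multitwist systems}

\begin{definition}[Multitwist system]
A \emph{multitwist system} consists of a finite set $\Omega$ of curves, a nonempty subset $V\subseteq\Omega$, a basic multicurve $K_v\subseteq\Omega$ for each $v\in V$, and a basic curve $z\notin\Omega$. We require that $K_v\cap V=\{v\}$, and that $K_v\cup K_{v'}$ is a multicurve whenever $v$ and $v'$ are disjoint. We write
\[Z=\{x\in\Omega\mid x\text{ is disjoint from }z\},\qquad V_z=\{v\in V\mid K_v\subseteq Z\}.\]
\end{definition}

\begin{definition}[Faithful weight]
A \emph{weight} $m$ assigns a nonzero integer $m(v,x)$ to each $v\in V$ and $x\in K_v$. It determines a homomorphism
\[\phi_m\colon A(V)\to A(\Omega),\qquad \phi_m(v)=\prod_{x\in K_v}x^{m(v,x)}.\]
The weight is \emph{faithful} if $\phi_m^{-1}(A(Z))=A(V_z)$.
\end{definition}

The map $\phi_m$ is always injective, since composing it with the retraction onto $A(V)$ gives a power map.

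\begin{example}
Let $\Omega=\{v,v',x\}$ be a basic multicurve, with $K_v=\{v,x\}$, $K_{v'}=\{v',x\}$ and $Z=V=\{v,v'\}$. Then $V_z=\varnothing$. For every weight $m$, the letter $x$ cancels in the image of $v^{m(v',x)}(v')^{-m(v,x)}$. Hence no weight is faithful.
\end{example}

\section{Rigid tuples and embeddings}\label{s:pin}

The following notion replaces the isolation of types by rigid tuples in~\cite{DKN}.

\begin{definition}[Pinning]
Let $X\subseteq R$ be finite sets of curves. We say that $R$ \emph{pins} $X$ if for every embedding $\theta\colon A(R)\to\Mod(\Sigma)$ there is an $h\in\Mod^\pm(\Sigma)$ such that, for all $x\in X$, the elements $\theta(x)$ and $T_{h(x)}$ have a common nontrivial power.
\end{definition}

This property persists when $R$ is enlarged or $X$ is shrunk, and it is invariant under $\Mod(\Sigma)$. Part (1) of the next lemma combines Theorem~\ref{t:al} with the algebraic characterization of twists due to Ivanov~\cite{Iva88}, in the form of the thick stars of Kim and Koberda~\cite{KK16}.

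\begin{lemma}\label{l:rules}
The following hold.
\begin{enumerate}
\item Every finite set of curves is pinned by some finite set.
\item If $R$ pins $X$, $R'$ pins $X'$, and $X\cap X'$ has trivial pointwise stabilizer in $\Mod^\pm(\Sigma)$, then $R\cup R'$ pins $X\cup X'$.
\item Suppose that $R$ pins $X$, that $\gamma$ is basic, and that $X$ contains two curves of $\C(W_{\{\gamma\}})$ which fill $W_{\{\gamma\}}$. Then $R\cup\{\gamma\}$ pins $X\cup\{\gamma\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that the set $X$ is as in Theorem~\ref{t:al}. For each $x\in X$ choose pants decompositions $P_x,P_x'$ with $P_x\cap P_x'=\{x\}$, and let $R$ be the union of all of these. Let $\theta$ be an embedding of $A(R)$.

The element $\theta(x)$ has infinite order and lies in the abelian group $\theta(A(P_x))$ of rank $\xi(\Sigma)\geq2$. By Theorem~\ref{t:blm}, we may choose a curve $c(x)$ in its canonical reduction system. A finite index subgroup of $\theta(A(P_x))$ fixes $c(x)$, and so commutes with $T_{c(x)}$. Since its rank is maximal, it contains a nontrivial power of $T_{c(x)}$. The same holds for $P'_x$. Hence a nontrivial power of $T_{c(x)}$ lies in
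\[\theta(A(P_x))\cap\theta(A(P'_x))=\langle\theta(x)\rangle.\]
Distinct vertices have no common nontrivial power in $A(R)$, and adjacent vertices commute. Thus $c\colon X\to\C(\Sigma)$ is injective and simplicial, and so it is induced by some $h\in\Mod^\pm(\Sigma)$.

(2) The two mapping classes obtained by restricting an embedding to $A(R)$ and to $A(R')$ agree on $X\cap X'$. Hence they are equal.

(3) Let $\theta$ be an embedding of $A(R\cup\{\gamma\})$, and let $h$ be given by its restriction to $A(R)$. Then $h^{-1}\theta(\gamma)h$ commutes with powers of the twists about the two given curves, and so fixes these curves. It has infinite order, so Lemma~\ref{l:stab} shows that it shares a nontrivial power with $T_\gamma$.
\end{proof}

\begin{proposition}[Pinning from a distance]\label{p:pin}
Let $X$ be a nonempty finite set of basic curves, and let $\Omega$ be a nonempty finite set of curves with $X\cap\Omega=\varnothing$. One can compute a finite set $R$ of curves such that $X\cup R$ pins $X$, and every curve of $R$ crosses every curve of $\Omega$.
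\end{proposition}

\begin{proof}
We first fix data depending only on $\Sigma$. Let $X_0$ be a finite set of curves which has trivial pointwise stabilizer in $\Mod^\pm(\Sigma)$ and contains an edge from each $\Mod(\Sigma)$--orbit of edges. Let $\mathcal S\subset\Mod(\Sigma)$ be a finite symmetric set which contains generators for the stabilizer of each $\alpha\in X_0$, and an element taking $\alpha'$ to $\alpha$ whenever $\alpha,\alpha'\in X_0$ are in the same orbit. Put $X_1=X_0\cup\mathcal S X_0$. Choose $R_1$ pinning $X_1$, and let $D$ be the diameter of $R_1$ in $\C(\Sigma)$.

\emph{Step 1: pinning a path.} Call $h_1,\dots,h_N\in\Mod(\Sigma)$ a \emph{chain} if $h_i^{-1}h_{i+1}\in\mathcal S$ for all $i$. For a chain we have $h_{i+1}X_0\subseteq h_iX_1\cap h_{i+1}X_1$. By Lemma~\ref{l:rules}(2) and induction, $\bigcup h_iR_1$ pins $\bigcup h_iX_1$.

We claim that for every finite path in $\C(\Sigma)$ there is a chain such that the sets $h_iX_0$ cover the path and each of them meets the path. Every edge of the path lies in a translate of $X_0$. It therefore suffices to join $h$ to $h'$ when a vertex $\gamma$ satisfies $\gamma=h\alpha=h'\alpha'$ with $\alpha,\alpha'\in X_0$. Choose $s\in\mathcal S$ with $s\alpha'=\alpha$. Then $(hs)^{-1}h'$ fixes $\alpha'$, so it is a product of elements of $\mathcal S$ that fix $\alpha'$. This gives a chain from $h$ to $h'$ all of whose translates of $X_0$ contain $\gamma$, and proves the claim. Note that $\bigcup h_iR_1$ lies within distance $D$ of the path.

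\emph{Step 2: moving away from $\Omega$.} Put $L_0=X$. For each $\gamma\in L_i$, apply Lemma~\ref{l:generic} with $K=\{\gamma\}$ and $Y=\Omega$, and let $L_{i+1}$ consist of all the resulting curves. Every curve of $L_i$ is at distance at least $i+1$ from every curve of $\Omega$. In particular, it crosses every curve of $\Omega$ if $i\geq1$.

Fix $\omega\in\Omega$ and put $k=\operatorname{diam}(\Omega)+D+1$. By Theorem~\ref{t:wright}, there is a finite path through all of $L_k$ that stays at distance at least $k+1$ from $\omega$. It stays at distance at least $D+2$ from $\Omega$. Take a chain for this path as in Step 1, and put
\[R=L_1\cup\dots\cup L_k\cup\bigcup_i h_iR_1.\]
Every curve of $R$ crosses every curve of $\Omega$. The set $\bigcup h_iR_1$ pins $L_k$. Applying Lemma~\ref{l:rules}(3) to the curves of $L_{k-1},\dots,L_0$ in turn, we see that $X\cup R$ pins $X$.

\emph{Step 3: effectiveness.} The conclusion follows from three properties of the sets $L_i$ and the chain:
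\begin{itemize}
\item for $i<k$, each $\gamma\in L_i$ is basic and $L_{i+1}$ contains a pair filling $W_{\{\gamma\}}$;
\item $L_k\subseteq\bigcup h_iX_0$;
\item every curve of $R$ crosses every curve of $\Omega$.
\end{itemize}
These are decidable, given the fixed finite data $X_0,\mathcal S,R_1$. An exhaustive search over $k$, the sets $L_i$ and the chain therefore finds a suitable $R$.
\end{proof}

\section{Interpreting multitwist systems}\label{s:interp}

In this section we prove Theorem~\ref{t:interp}. Fix a multitwist system.

\subsection{The graph $\Lambda$}

We choose new basic curves successively, by Lemma~\ref{l:generic}. At each stage, $Y$ consists of $\Omega$, $z$, and all curves chosen earlier.
\begin{enumerate}
\item For each $v\in V$ and $x\in K_v$, choose a curve $t_{v,x}$ that is disjoint from the curves of $K_v\setminus\{x\}$ and crosses all other curves of $Y$. Let $T$ consist of $z$ and all the $t_{v,x}$.
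\item Then, for each $v\in V$, choose $\alpha_v,\beta_v$ filling $W_{K_v}$ and crossing all curves of $Y\setminus K_v$. Let $P$ consist of all the $\alpha_v$ and $\beta_v$.
\end{enumerate}
These curves can be found by search. Put $X=T\cup P$, and let $R$ be given by Proposition~\ref{p:pin}. We may assume that $R\cap X=\varnothing$. Put $\Gamma=\Omega\cup X\cup R$.

We define $\Lambda$ by taking the induced subgraph of $\C(\Sigma)$ on $V\cup X\cup R$, and deleting all edges between $T$ and $V$ except those joining $z$ to $V_z$. The neighbors of $v\in V$ outside $V$ are thus $\alpha_v$ and $\beta_v$, together with $z$ if $v\in V_z$.

No vertex of $\Lambda$ is adjacent to all others: there are no edges between $T$ and $P$, between $R$ and $V$, or between $V$ and the $t_{v,x}$. Hence $A(\Lambda)$ has trivial center. Theorem~\ref{t:interp} now follows from the next two lemmas.

\subsection{From embeddings to weights, and back}

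\begin{lemma}
If $A(\Lambda)$ embeds in $\Mod(\Sigma)$, then there is a faithful weight.
\end{lemma}

\begin{proof}
Let $\theta$ be an embedding. The set $X\cup R$ spans the same graph in $\Lambda$ as in $\C(\Sigma)$, and it pins $X$. After conjugating $\theta$ in $\Mod^\pm(\Sigma)$ and precomposing with a power map, we may assume that $\theta(y)$ is a nontrivial power of $T_y$ for each $y\in X$.

For $v\in V$, the element $\theta(v)$ then fixes $\alpha_v$ and $\beta_v$. By Lemma~\ref{l:stab}, after precomposing with another power map we have
\[\theta(v)=\prod_{x\in K_v}T_x^{m(v,x)}\]
for some integers $m(v,x)$. If $m(v,x)=0$, then $\theta(v)$ commutes with $\theta(t_{v,x})$. This is impossible, because $v$ and $t_{v,x}$ are not adjacent in $\Lambda$. Thus $m$ is a weight.

On $A(V)$, the map $\theta$ is the composition of $\phi_m$ with $x\mapsto T_x$. If $w\in A(V)$ and $\phi_m(w)\in A(Z)$, it follows that $\theta(w)$ commutes with $\theta(z)$. Then $w$ commutes with $z$ in $A(\Lambda)$, and so $w\in A(V_z)$. Hence $m$ is faithful.
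\end{proof}

\begin{lemma}
If there is a faithful weight $m$, then $A(\Lambda)$ embeds in $\Mod(\Sigma)$.
\end{lemma}

\begin{proof}
Extend $\phi_m$ to a homomorphism $\Phi\colon A(\Lambda)\to A(\Gamma)$ by the identity on $X\cup R$. This is possible by our description of the neighbors of $v\in V$. By Theorem~\ref{t:kob}, it suffices to show that $\Phi$ is injective.

Put $\Lambda'=\Lambda\setminus T$ and $\Gamma'=\Gamma\setminus T$. Then $\Lambda'$ is an induced subgraph of $\Gamma'$. The restriction $\Phi'\colon A(\Lambda')\to A(\Gamma')$, followed by the retraction onto $A(\Lambda')$, is a power map. Hence $\Phi'$ is injective, and
\begin{equation}\label{e:support}
\Phi'(w)\in A(U)\ \Longrightarrow\ w\in A(U\cap\Lambda')\qquad\text{for }U\subseteq\Gamma'.
\end{equation}
The curves of $T$ pairwise cross. Thus $A(\Lambda)$ and $A(\Gamma)$ are multiple HNN extensions of $A(\Lambda')$ and $A(\Gamma')$ with stable letters $T$. By Britton's lemma, it is enough to prove that for $y\in T$ and $w\in A(\Lambda')$,
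\[\Phi'(w)\in A(\lk_\Gamma y)\ \Longrightarrow\ w\in A(\lk_\Lambda y).\]

Since $y$ crosses all curves of $P$, we have $\lk_\Gamma y=\Omega_y\cup R_y$ with $\Omega_y\subseteq\Omega$ and $R_y\subseteq R$. There are no edges between $\Omega$ and $R$. By \eqref{e:support}, we therefore have $w\in A(\Omega_y\cap V)*A(R_y)$. The map $\Phi'$ sends this free product into $A(\Omega)*A(R_y)$, injectively on each factor. So every syllable $u\in A(\Omega_y\cap V)$ in the normal form of $w$ satisfies $\phi_m(u)\in A(\Omega_y)$.

If $y=z$, then $\Omega_y=Z$, and $u\in A(V_z)$ because $m$ is faithful. If $y=t_{v,x}$, then $\Omega_y=K_v\setminus\{x\}$. Here $u$ would be a nontrivial power of $v$, whose image has nonzero exponent sum in $x$, so there are no such syllables. In both cases $w\in A(\lk_\Lambda y)$.
\end{proof}

\section{Counter graphs and their multitwist systems}\label{s:counter}

\subsection{Counter graphs}

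Instructions in a group can be run backwards, so we need an unoriented model of computation.

\begin{definition}[Counter graph]
A \emph{counter graph} $\G$ is a finite oriented graph without loops, with two distinct marked vertices $q_0,q_1$, in which each edge is labeled $\add_l$ or $\test_l$ for some $l\in\{1,2\}$.

Its \emph{configuration graph} is unoriented, and has a vertex $(q,c)$ for each vertex $q$ of $\G$ and each $c=(c_1,c_2)\in\Z^2$. Let $\epsilon_1,\epsilon_2$ be the standard basis of $\Z^2$. An edge from $q$ to $q'$ labeled $\add_l$ joins $(q,c)$ to $(q',c+\epsilon_l)$ for all $c$. One labeled $\test_l$ joins $(q,c)$ to $(q',c)$ whenever $c_l=0$.

Let $\G^*$ be the component of $(q_0,0)$. We say that $\G$ \emph{halts} if $(q_1,0)\in\G^*$. We say that $\G$ \emph{escapes} if $\G^*$ is a tree and $(q_1,0)\notin\G^*$.
\end{definition}

The next lemma uses the arithmetic encoding of machines due to Minsky~\cite{Min} and Conway~\cite{Con}. Kazachkov~\cite{Kaz} also uses the unoriented graph of such an encoding. We need in addition to exclude cycles.

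\begin{lemma}\label{l:machine}
For every recursively enumerable set $E\subseteq\mathbb N$ there is a computable sequence of counter graphs $\G_n$ such that $\G_n$ halts if $n\in E$, and escapes if $n\notin E$.
\end{lemma}

\begin{proof}
By~\cite{Min}, there is a register machine which, started at an instruction $q_*$ with $n$ in its first register and zero in the others, reaches its halting instruction $q_1$ if and only if $n\in E$. Every other instruction either increments a register, or decrements a register if it is positive and branches if it is zero. After each step we insert a new instruction incrementing a new register. Then no instruction leads directly to itself, and an infinite run never repeats a configuration.

Encode the register contents $r_1,r_2,\dots$ by the integer $2^{r_1}3^{r_2}5^{r_3}\cdots$. For the register with prime $p$, an increment becomes the rule $(q,t)\mapsto(q',pt)$. A conditional decrement becomes the rules $(q,pt)\mapsto(q',t)$ and $(q,pt+r)\mapsto(q'',pt+r)$ for $0<r<p$. Letting $t$ range over $\Z$, we obtain finitely many rules
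\begin{equation}\label{e:rule}
(q,pt+r)\longmapsto(q',p't+r'),\qquad p,p'\geq1,\quad q\neq q',
\end{equation}
with disjoint domains. They define a partial map $F$, which is undefined over $q_1$. Let $\mathcal F$ be the graph with an edge from $\eta$ to $F(\eta)$ for each $\eta$ in the domain of $F$.

If $n\in E$, the component of $(q_*,2^n)$ in $\mathcal F$ contains a point over $q_1$. If $n\notin E$, the forward orbit of $(q_*,2^n)$ is infinite, and the forward orbit of every point of the component merges with it. The component then contains no point over $q_1$ and no periodic point. Since each vertex has at most one outgoing edge, a cycle would be a periodic orbit. So the component is a tree.

We now build $\G_n$. We allow edges and loops labeled by vectors of $\Z^2$, which add that vector to $c$. Each abbreviates a path of at least two suitably oriented $\add$ edges, and expanding it only subdivides the configuration graph. Start with one vertex for each instruction. For each rule \eqref{e:rule}, attach a path
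\[q\xrightarrow{\ \test_2\ }\bullet\xrightarrow{\ (-r,0)\ }\ell\xrightarrow{\ \test_1\ }\ell'\xrightarrow{\ \test_2\ }\bullet\xrightarrow{\ (r',0)\ }q'\]
with new interior vertices, a loop labeled $(-p,1)$ at $\ell$, and a loop labeled $(p',-1)$ at $\ell'$.

The loops lift to the lines $c_1+pc_2=\text{const}$ over $\ell$ and $c_1+p'c_2=\text{const}$ over $\ell'$. Each line has exactly one point with $c_2=0$, and at most one with $c_1=0$. Hence the part of the configuration graph contributed by this rule is a disjoint union of trees. For each $t\in\Z$, one of these trees meets the fibers over $q$ and $q'$ exactly in $(q,(pt+r,0))$ and $(q',(p't+r',0))$. Each of the other trees meets these fibers in at most one point. So the components through the points $(q,(t,0))$, with $q$ an instruction, form a subdivision of $\mathcal F$ with trees attached at single points.

Finally, add a new vertex $q_0$, an edge from $q_0$ to $q_*$ labeled $(2^n,0)$, and a loop at $q_1$ labeled $(1,0)$. If $n\in E$, this loop completes a path from $(q_0,0)$ to $(q_1,0)$. If $n\notin E$, the loop is never reached and the new edge contributes only pendant edges, so $\G_n$ escapes.
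\end{proof}

\subsection{Registers and moves}

Fix a counter graph $\G$. We subdivide it to get a graph whose vertices we call \emph{states}. Each state has a \emph{color} in $\{0,1,2,3\}$, and each edge $e$ has a set of \emph{tests} $I(e)\subseteq\{1,\dots,5\}$. The vertices of $\G$ have color $0$. An edge of $\G$ from $q$ to $q'$ is replaced by one of the following paths, where $(j)$ denotes a new state of color $j$:
\begin{align*}
\add_l&:\quad q\xrightarrow{\{3,4\}}(3)\xrightarrow{\{3,5\}}(0)\xrightarrow{\{3,5\}}(l)\xrightarrow{\{3,4\}}q',\\
\test_l&:\quad q\xrightarrow{\{l,3,4\}}(3)\xrightarrow{\{l,3,4\}}q'.
\end{align*}
The resulting graph is simplicial. We write its edges as $e=\{s,s'\}$, where $s$ has color $0$ and $s'$ has nonzero color.

Let $\Delta$ be the graph whose vertices are the states and five further letters $x_1,\dots,x_5$. Two distinct vertices of $\Delta$ are adjacent unless they are states of the same color. Thus
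\[A(\Delta)=F_0\times F_1\times F_2\times F_3\times\Z^5,\]
where $F_j$ is free on the states of color $j$.

The set $V$ of \emph{moves} consists of $a_1,\dots,a_4$, the edges $e$, and two letters $\In$ and $\Out$. Table~\ref{tab:moves} gives each move $v$ an \emph{effect} $\rho(v)\in A(\Delta)$ and a \emph{guard} $D(v)\subseteq\Delta$. Note that $\rho(v)\in A(D(v))$.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|}
\hline
\textbf{Move} $v$&\textbf{Effect} $\rho(v)$&\textbf{Guard} $D(v)$\\
\hline
$a_1$&$x_1x_3$&all $x_i$, and the states of color $1$\\
$a_2$&$x_2x_3$&all $x_i$, and the states of color $2$\\
$a_3$&$x_3$&all $x_i$, and the states of color $3$\\
$a_4$&$x_3x_4x_5$&all $x_i$, and the states of colors $1,2,3$\\
$e=\{s,s'\}$&$s^{-1}s'$&$s$, $s'$, and the $x_i$ with $i\notin I(e)$\\
$\In$&$q_0x_5^{-1}$&$q_0$, $x_5$\\
$\Out$&$1$&$q_1$, $x_5$\\
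\hline
\end{tabular}
\medskip
\caption{The moves associated to a counter graph.}\label{tab:moves}
\end{table}

Let $\Omega$ be the graph on $V\sqcup\Delta$ obtained from $\Delta$ by joining each $v\in V$ to $D(v)$, and joining $a_1,\dots,a_4$ to each other. Let $K_v$ consist of $v$ and the letters occurring in $\rho(v)$. This is a clique with at most four vertices, and $K_{a_i}\cup K_{a_j}$ is also a clique. Finally, adjoin a vertex $z$ with link $V$. Then $Z=V$ and $V_z=\{\Out\}$.

\subsection{Realization on the surface}

The graph $\Omega$ can be arbitrarily large, but it always fits on $\Sigma$.

\begin{proposition}\label{p:realize}
The graph $\Omega\cup\{z\}$ embeds in $\C(\Sigma)$ as an induced subgraph, in such a way that $z$ and all the $K_v$ are basic. Thus $\G$ gives rise to a multitwist system on $\Sigma$, which can be computed by search.
\end{proposition}

\begin{proof}
We first work in a large disk in $\mathbb R^2$ with $32$ marked points. An arc joining two marked points stands for the curve surrounding it. Disjoint arcs give disjoint curves. Non-isotopic arcs with a common endpoint give crossing curves. So do arcs with distinct endpoints that meet exactly once, transversely, by the bigon criterion.

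Take the horizontal segments
\begin{gather*}
z=[0,10]\times\{0\},\qquad a_1=[\tfrac32,\tfrac92]\times\{1\},\qquad a_3=[\tfrac12,\tfrac72]\times\{2\},\\
a_4=[\tfrac32,\tfrac52]\times\{3\},\qquad a_2=[\tfrac12,\tfrac92]\times\{4\},
\end{gather*}
and the vertical segments
\begin{gather*}
\sigma_1=\{1\}\times[-1,5],\qquad \sigma_0=\{2\}\times[-1,5],\qquad \sigma_2=\{3\}\times[-1,\tfrac72],\\
\sigma_3=\{4\}\times[-1,5],\qquad x_i=\{4+i\}\times[-1,1]\quad(1\leq i\leq5).
\end{gather*}
Mark their $28$ endpoints. For each $j$, also mark the point $o_j$ at height $-2$ directly below $\sigma_j$. Every vertical segment meets $z$ once. For $l\leq3$, the segment $a_l$ meets exactly those $\sigma_j$ with $j\neq l$, while $a_4$ meets only $\sigma_0$. No $a_l$ meets any $x_i$.

Let $\tau_j$ be the twist about a curve closely surrounding the segment from $o_j$ to the lower end of $\sigma_j$. Represent the states of color $j$ by distinct arcs $\tau_j^i(\sigma_j)$. Each meets the horizontal segments just as $\sigma_j$ does. They lie in a thin disk containing $o_j$ and the ends of $\sigma_j$, and the curves of any two of them fill this disk. We have now realized the subgraph induced on $\Delta\cup\{z,a_1,\dots,a_4\}$.

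We realize the remaining moves one at a time, by arcs joining the two endpoints of $a_1$. For such a move $v$, the guard $D(v)$ consists of disjoint arcs, each meeting $z$ once. Their union with $z$ is a tree. Let $N_v$ be a thin disk around this tree, and let $W$ be its complement.

We claim that every curve constructed so far, other than those of $D(v)\cup\{z\}$, cuts $W$. Such a curve would otherwise be isotopic into $N_v$, and both endpoints of its arc would lie in $N_v$. It would then be a state having the same color $j$ as a different state in $D(v)$. These two states fill a disk containing $o_j$, whereas $o_j\notin N_v$. This proves the claim.

Choose an arc in $W$ joining the endpoints of $a_1$, and apply to it a high power of a pseudo-Anosov map of $W$ fixing the marked points. By Theorem~\ref{t:mm}(1) and (2), the resulting curve crosses all earlier curves except those of $D(v)\cup\{z\}$, from which it is disjoint. We take it as $v$. This completes the realization in the disk.

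If $g<16$, then $b\geq33$. We include the disk in $\Sigma$, sending marked points to punctures, and we are done.

If $g\geq16$, we pass to the double cover of the disk branched over the marked points. It has genus $15$ and two boundary components, so it embeds in $\Sigma$ as an essential subsurface. Each arc lifts to a curve. By the Birman--Hilden theorem~\cite[Section 9.4]{FM}, lifting embeds $B_{32}$ in the mapping class group of the cover, and sends the half twist about an arc to the Dehn twist about its lift. Equality and commutation of these twists are therefore unchanged, and the lifts span the same graph. The complement of at most four disjoint arcs is connected and contains a branch point, so its preimage is connected. Hence $z$ and the $K_v$ lift to basic multicurves.
\end{proof}

\section{Legal words and undecidability}\label{s:words}

We now study the weights of the system associated to $\G$. Since $Z=V$ and $V_z=\{\Out\}$, a weight $m$ is faithful exactly when $\phi_m^{-1}(A(V))=\langle\Out\rangle$.

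\subsection{Legal words}

Let $\rho_m\colon A(V)\to A(\Delta)$ be $\phi_m$ followed by the retraction onto $A(\Delta)$. Thus $\phi_m(v)=v^{m(v,v)}\rho_m(v)$. The \emph{standard weight} has $m(v,v)=1$ and $\rho_m=\rho$, as in Table~\ref{tab:moves}. We write $\phi$ for its homomorphism.

\begin{definition}[Legal word]
A move $v$ is \emph{enabled} at an element of $A(\Delta)$ if that element lies in $A(D(v))$. A word in $V^{\pm1}$ is \emph{$m$--legal} if, for each of its prefixes $uv^{\pm1}$, the move $v$ is enabled at $\rho_m(u)$. For the standard weight we simply say \emph{legal}.
\end{definition}

Since $\rho_m(v)\in A(D(v))$, a move stays enabled while it is being applied. In particular, legal steps can be reversed.

\begin{lemma}\label{l:legal}
Let $w$ be a word in $V^{\pm1}$.
\begin{enumerate}
\item If $w$ is $m$--legal and $\rho_m(w)=1$, then $\phi_m(w)\in A(V)$.
\item If $w$ is geodesic in $A(V)$ and $\phi(w)\in A(V)$, then $w$ is legal and $\rho(w)=1$.
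\end{enumerate}
\end{lemma}

\begin{proof}
(1) At each prefix $uv^{\pm1}$, the element $\rho_m(u)$ commutes with $v$ in $A(\Omega)$. By induction, $\phi_m(u)\in A(V)\rho_m(u)$ for every prefix $u$.

(2) Retracting onto $A(\Delta)$ gives $\rho(w)=1$, and retracting onto $A(V)$ gives $\phi(w)=w$. Fix a move $v$, and view $A(\Omega)$ as an HNN extension with stable letter $v$. The word $w$ is reduced in the sense of Britton, because it is geodesic. Spell $\phi(w)$ by replacing each letter $y^{\pm1}$ of $w$ with $y^{\pm1}\rho(y)^{\pm1}$. This word represents the same element as $w$ and has the same number of letters $v^{\pm1}$, so it is also reduced.

By Britton's lemma, the prefixes preceding corresponding occurrences of $v^{\pm1}$ differ by an element of $A(\lk v)$. That is, $u^{-1}\phi(u)\in A(\lk v)$ for each prefix $uv^{\pm1}$ of $w$. Retracting onto $A(\Delta)$ gives $\rho(u)\in A(D(v))$.
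\end{proof}

\subsection{Escaping graphs}

\begin{proposition}\label{p:escape}
If $\G$ escapes, then the standard weight is faithful.
\end{proposition}

\begin{proof}
Suppose that $u\in A(V)$ has exponent sums $\mathbf n=(n_1,\dots,n_4)$ in $a_1,\dots,a_4$, and exponent sum $k$ in $\In$. Then
\[\rho(u)=f\cdot x_1^{n_1}\,x_2^{n_2}\,x_3^{n_1+n_2+n_3+n_4}\,x_4^{n_4}\,x_5^{n_4-k},\]
where $f\in F_0\times\dots\times F_3$ has total exponent sum $k$. We call $\rho(u)$ a \emph{position} of \emph{mass} $k$, and denote it by $[f,\mathbf n]$. From Table~\ref{tab:moves}, the moves are enabled as follows:
\begin{itemize}
\item $a_j$ with $j\leq3$, when $f\in F_j$; and $a_4$, when $f\in F_1\times F_2\times F_3$;
\item $e=\{s,s'\}$, when $f\in\langle s,s'\rangle$ and $x_i$ has exponent zero for all $i\in I(e)$;
\item $\In$, when $f\in\langle q_0\rangle$ and $\mathbf n=0$;
\item $\Out$, when $f\in\langle q_1\rangle$ and $\mathbf n=0$.
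\end{itemize}

The group $A(V\setminus\{\Out\})$ is the free product of $\Z^4=\langle a_1,\dots,a_4\rangle$, of $\langle\In\rangle$, and of the groups $\langle e\rangle$. The map $\rho$ is injective on each factor. If some moves of a factor are enabled at a position, we call the orbit of the position under these moves a \emph{cell} of that factor. The same moves of that factor are enabled throughout the cell. Let $\I$ be the bipartite graph joining each position to the cells containing it. The syllables of a nonempty legal geodesic word $u$ without $\Out^{\pm1}$ trace a nontrivial path in $\I$ from $1$ to $\rho(u)$, and this path does not backtrack.

\medskip\noindent\textbf{Claim.} \emph{The component of $1$ in $\I$ is a tree, and $1$ is its only position at which $\Out$ is enabled.}
\medskip

The only cell of $\In$ is $\{[q_0^k,0]\mid k\in\Z\}$. All other moves preserve the mass. Delete this cell from $\I$, and let $\I_k$ be the component of $[q_0^k,0]$ in what remains. It suffices to show that each $\I_k$ is a tree in which $\Out$ is enabled at no position other than $1$.

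For an edge $e=\{s,s'\}$, no move other than $e$ is enabled at a position $[s^i(s')^{i'},\mathbf n]$ with $i,i'\neq0$. Such a position is thus a leaf of $\I$.

Suppose that $k=0$. The positions $[1,\mathbf n]$ form one cell of $\Z^4$. Every other cell of $\I_0$ through one of them is a cell of some $e$, and all its other positions are leaves. So $\I_0$ is a tree, and $\Out$ is enabled only at $[1,0]=1$.

Suppose that $k\neq0$. A cell of $e=\{s,s'\}$ of mass $k$ consists of $[s^k,\mathbf n]$, of $[(s')^k,\mathbf n]$, and of leaves. No cell of $\Z^4$ contains $[s^k,\mathbf n]$. If $s'$ has color $j$, the cell of $\Z^4$ through $[(s')^k,\mathbf n]$ is obtained by varying $n_j$ and $n_4$. Each of the two edges at $s'$ is enabled at no more than one position of this cell, since its tests prescribe both $n_4$ and $n_1+\dots+n_4$. The remaining positions of the cell are leaves.

For $c\in\Z^2$ put
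\[\nu_k(c)=k\,(c_1,\ c_2,\ -c_1-c_2,\ 0).\]
The path replacing an $\add_l$ edge from $q$ to $q'$ can always be entered from $[q^k,\nu_k(c)]$. By the previous paragraph there is exactly one way to traverse it, along which $\mathbf n$ takes the values
\begin{equation}\label{e:add}
\nu_k(c),\qquad \nu_k(c)+k\,(0,0,-1,1),\qquad \nu_k(c+\epsilon_l).
\end{equation}
Entering from $[(q')^k,\nu_k(c+\epsilon_l)]$ gives the same route in reverse. The path replacing a $\test_l$ edge can be entered from either end with $\mathbf n=\nu_k(c)$ exactly when $c_l=0$. It is then traversed in exactly one way, with $\mathbf n$ unchanged.

Consequently $\I_k$ is a subdivision of $\G^*$ with trees attached at single points, where $(q,c)$ corresponds to $[q^k,\nu_k(c)]$. Since $\G$ escapes, $\I_k$ is a tree that does not contain $[q_1^k,0]$. This proves the claim.

Now let $w$ be a geodesic word with $\phi(w)\in A(V)$. By Lemma~\ref{l:legal}(2), it is legal and $\rho(w)=1$. Let $u$ be its longest prefix without $\Out^{\pm1}$. Either $u=w$, or $\Out$ is enabled at $\rho(u)$. In both cases $\rho(u)=1$, and so $u$ is empty by the claim. Thus $w$ is empty or begins with $\Out^{\pm1}$. Since $\phi(\Out)=\Out$, induction on length gives $w\in\langle\Out\rangle$.
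\end{proof}

\subsection{Halting graphs}

\begin{proposition}\label{p:halt}
If $\G$ halts, then no weight is faithful.
\end{proposition}

\begin{proof}
Let $m$ be a weight. We build an $m$--legal word that starts with $\In^N$ and does not use $\In$ again. The integer $N\neq0$ will be chosen later, and until then we allow rational exponents.

For a prefix $u$ of the word extending $\In^N$, let $n_l$ be the exponent sum of $a_l$ in $u$. Put
\[n_l'=m(a_l,x_3)\,n_l,\qquad \kappa=-\,\frac{m(a_4,x_3)\,m(\In,x_5)}{m(a_4,x_5)}\,N.\]
The exponents of $x_1,\dots,x_5$ in $\rho_m(u)$ vanish if and only if, respectively,
\[n_1'=0,\qquad n_2'=0,\qquad n_1'+n_2'+n_3'+n_4'=0,\qquad n_4'=0,\qquad n_4'=\kappa.\]
These are the conditions for the standard weight, with $(\mathbf n',\kappa)$ in place of $(\mathbf n,k)$.

Take a path in $\G^*$ from $(q_0,0)$ to $(q_1,0)$, and follow the corresponding sequence of states. After $\In^N$, the component of $\rho_m$ in $F_0\times\dots\times F_3$ is a nontrivial power of $q_0$, and $\mathbf n'=\nu_\kappa(0)$. To cross an edge $e$, apply the power of $e$ that cancels the current state letter. This leaves a nontrivial power of the next state letter. At a state of color $j\neq0$ on an $\add$ path, apply powers of $a_j$ and $a_4$ so that $\mathbf n'$ changes as in \eqref{e:add} or its reverse, with $\kappa$ in place of $k$. On a $\test$ path, leave $\mathbf n'$ unchanged. Each move is enabled when it is applied.

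Each of the finitely many exponents used is a fixed rational multiple of $N$. Choose $N$ so that all of them are integers. We obtain an $m$--legal word $u$ for which $\mathbf n'=0$ and $\rho_m(u)\in\langle q_1,x_5\rangle$. Thus $\Out$ is enabled at $\rho_m(u)$.

The word $w=u\cdot\Out\cdot u^{-1}$ is therefore $m$--legal, and $\rho_m(w)=1$. By Lemma~\ref{l:legal}(1), we have $\phi_m(w)\in A(V)$. The element $u\in A(V\setminus\{\Out\})$ is nontrivial, because its exponent sum in $\In$ is $N$. Since $A(V)=A(V\setminus\{\Out\})*\langle\Out\rangle$, it follows that $w\notin\langle\Out\rangle$. Hence $m$ is not faithful.
\end{proof}

\subsection{Mapping class groups and braid groups}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $E\subseteq\mathbb N$ be recursively enumerable and not recursive. Given $n$, we compute the counter graph $\G_n$ of Lemma~\ref{l:machine}, then a multitwist system on $\Sigma$ by Proposition~\ref{p:realize}, and then a graph $\Lambda_n$ by Theorem~\ref{t:interp}. By Propositions~\ref{p:escape} and~\ref{p:halt},
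\[A(\Lambda_n)\text{ embeds in }\Mod(\Sigma)\quad\Longleftrightarrow\quad n\notin E.\]
The complement of $E$ is not recursively enumerable, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:braid}]
Let $\Sigma$ be the sphere with $n+1\geq33$ punctures. The quotient of $B_n$ by its center is a subgroup of $\Mod(\Sigma)$, and the pure braid group is the direct product of $\Z$ with a finite index subgroup of $\Mod(\Sigma)$; see~\cite[Chapter 9]{FM}.

Suppose that $A(\Lambda)$ has trivial center. If it embeds in $B_n$, then its image meets the center trivially, so it embeds in $\Mod(\Sigma)$. If it embeds in $\Mod(\Sigma)$, then a power map moves its image into any given finite index subgroup, so it embeds in $B_n$. This applies to all the graphs constructed in the proof of Theorem~\ref{t:main}.
\end{proof}

\end{document}
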